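\documentclass{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}

\begin{document}

\title{Heegaard Floer homology and the depth of taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a surface of genus at least two in a closed irreducible $3$--manifold, and suppose that the topmost term of Heegaard Floer homology with respect to $F$ has dimension $r>0$. We show that $F$ is a leaf of a taut foliation of depth at most $2\lfloor\log_2r\rfloor$. The case $r=1$ is Ni's fibration theorem. The same bound holds for sutured manifolds, which proves a conjecture of Juh\'asz. We give examples showing that the logarithmic growth is optimal, and that a stronger bound proposed by Juh\'asz for knots is false.
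\end{abstract}

\section{Introduction}

Heegaard Floer homology \cite{OS1} determines the Thurston norm of a closed $3$--manifold \cite{OS3}. It also recognizes fibrations. This was shown for knots by Ghiggini \cite{Gh} and Ni \cite{Ni1}, and for closed manifolds by Ni \cite{Ni2}: if $Y$ is irreducible, $F\subset Y$ is a connected surface of genus $g\ge2$, and
$$HF^+(Y,[F],g-1)=\bigoplus_{\langle c_1(\mathfrak s),[F]\rangle=2g-2}HF^+(Y,\mathfrak s)$$
is isomorphic to $\mathbb Z$, then $F$ is a fibre of a fibration over the circle.

A fibration is a taut foliation of depth zero, and Gabai \cite{G1} proved that a taut surface is always a leaf of a taut foliation of finite depth. We show that the size of the above group bounds this depth. Unless otherwise stated, Floer homology has coefficients in $\mathbb F=\mathbb Z/2$. Our main theorem is:

\begin{thm}\label{Main}
Let $Y$ be a closed, oriented, irreducible $3$--manifold, let $F\subset Y$ be a closed connected oriented surface of genus $g\ge2$, and let
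$$r=\dim HF^+(Y,[F],g-1).$$
If $r\ne0$, then $F$ is a leaf of a taut foliation of depth at most $2\lfloor\log_2r\rfloor$. If $r\ge2$ and $\pi_1(Y)$ contains no $\mathbb Z\oplus\mathbb Z$, then $F$ is also a leaf of a taut foliation of depth at most $2+2\log_3(r/2)$.
\end{thm}

Taking $r=1$ recovers \cite[Theorem 1.1]{Ni2}. We know of no earlier bound for closed manifolds when $r>1$. The proof also applies to sutured manifolds.

\begin{thm}\label{Sutured}
If $(M,\gamma)$ is a taut balanced sutured manifold and
$$\dim SFH(M,\gamma)<2^{k+1},$$
then $(M,\gamma)$ has a taut foliation of depth at most $2k$. If $H_2(M)=0$, the dimension may be taken over any field.
\end{thm}

For $H_2(M)=0$ this was conjectured by Juh\'asz \cite{Ju3}; see also \cite[Conjecture 1.3]{Li}. Juh\'asz proved that such a manifold has a hierarchy of length at most $2k$. His hierarchy involves arbitrary product annuli, so Gabai's construction does not turn it into a foliation of depth $2k$. The best bound known for the depth of a foliation was $2^{k+6}$, due to Li \cite{Li}, again for $H_2(M)=0$. Other related results are the detection of depth one foliations \cite{AFJ}, and the description of the knots in $S^3$ whose topmost term has dimension two \cite{BS,LY}.

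Juh\'asz also asked whether $\mathrm{rank}\,\widehat{HFK}(Y,J,g(J))<2^k$, for a knot $J$ in a rational homology sphere, implies that the exterior of $J$ has a taut foliation of depth at most $k$ transverse to the boundary \cite[Question 9.14]{Ju2}. The next theorem shows that the answer is no.

\begin{thm}\label{Examples}
There is a constant $C$ with the following property. For each $n\ge0$ there are a closed irreducible manifold $Y_n$ containing a genus two surface $F$, and a null-homologous genus one knot $J_n$ in a rational homology sphere, such that:

\noindent{\rm(1)} $HF^+(Y_n,[F],1)$ and $\widehat{HFK}(J_n,1)$ have the same dimension $r_n>0$, where $r_0=2$, $r_1\le6$ and $r_n\le C^{n+1}$;

\noindent{\rm(2)} every taut foliation of $Y_n$, and every taut foliation of the exterior of $J_n$ transverse to the boundary, has depth at least $2n+2$.
\end{thm}

The knot $J_1$ is a counterexample to Juh\'asz's question with $k=3$. The manifolds $Y_0$ and $Y_1$ attain the first bound in Theorem~\ref{Main}, and the whole family shows that $\log r$ is the correct order of growth.

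\begin{rem}
We do not determine the best asymptotic constant in front of $\log_2r$. In particular, we do not know whether the depth is always at most $\log_2r+O(1)$.
\end{rem}

As in \cite{Ju3}, the proof repeatedly removes the product regions and then halves the Floer homology. There are three ingredients.

\noindent(I)\quad A substitute for $\dim SFH$ when $R(\gamma)$ has closed components. It is controlled by the excision theorem of Kronheimer and Mrowka \cite{KM}.

\noindent(II)\quad A halving theorem with no hypothesis on $H_2$. For $H_2=0$ this is due to Juh\'asz \cite{Ju3}, and the cut-and-paste argument behind it goes back to \cite{Gh,Ni1}. The pieces to which it applies are a variant of the guts of \cite{AZ}.

\noindent(III)\quad A way to deal with all product regions at the cost of one unit of depth. We use Gabai's spiralling construction, with very different multiplicities along the sutures, to make the product regions noncompact. After that, every cohomology class on the remaining piece extends over them. This is the main new step.

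\section{Sutured Floer homology and closed surfaces}

\subsection{Preliminaries}

All manifolds are oriented. Foliations are $C^0$, cooriented and of codimension one. A compact leaf has depth $0$, and a leaf $\ell$ has depth at most $j$ if $\overline\ell-\ell$ consists of leaves of depth at most $j-1$.

We use the terminology of \cite{G1,Ju2}, and denote a sutured manifold by a single letter $K$. All components of $\gamma=\gamma(K)$ are annuli. The result of decomposing along $S$ is $K_S$, and the {\it trace} of $S$ is $S\cap R(K)$. A surface is {\it open} if it has no closed components. Let $\mathcal S$ be the class of taut sutured manifolds without closed components in which every closed component of $R$ has genus at least two.

An oriented $1$--manifold $\omega\subset R(K)$ is {\it standard} if its intersection with each component $V$ of $R(K)$ is one of the following: a possibly empty family of parallel, coherently oriented, non-separating closed curves; or a family of arcs whose endpoints on any one component of $\partial V$ have the same sign. We need two results from sutured manifold theory.

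\medskip
\noindent(G1)\quad Decomposition along a product disk or an incompressible product annulus neither creates nor destroys tautness. A surface with standard trace which gives a taut decomposition is incompressible, and any union of its components also gives a taut decomposition. See \cite[Lemma 3.12]{G1} and \cite[Lemma 0.4]{G2}.

\noindent(G2)\quad Suppose $K$ is taut, $\alpha\in H^1(K)$ is nonzero on $\partial K$, and $\omega$ is standard and dual to $\alpha|_{R(K)}$. Then there is a surface dual to $\alpha$, with trace $\omega$, which gives a taut decomposition. See \cite[Lemmas 0.6 and 0.7]{G2}, and also \cite[Section 2]{Sch} and \cite[Theorem 2.8]{Ni3}.

\begin{lem}\label{Classes}
If a component $V$ of $R(K)$ has positive genus, then some $\alpha\in H^1(K)$ vanishes on all the sutures and is nonzero on $V$. The restriction of such a class to $R(K)$ is dual to a standard family of closed curves. If $R(K)$ is planar, the restriction of any class is dual to a standard family of arcs.
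\end{lem}
\begin{proof}
Attach a $2$--handle along every suture. Then $V$ closes up to a boundary component of positive genus. The kernel of the map from its first rational homology to that of the $3$--manifold is isotropic, so the map is nonzero. This gives $\alpha$. The second statement holds because a primitive class on a closed surface is dual to a simple closed curve. The third holds because a class on a planar surface is determined by its values on the boundary circles.
\end{proof}

For a closed surface $\Sigma$ in a closed manifold $Z$, write $HF^+(Z|\Sigma)$ and $HM(Z|\Sigma)$ for the summands on which $c_1$ evaluates to $-\chi(\Sigma_i)$ on each component $\Sigma_i$. We use the following facts about a balanced sutured manifold $K$.

\medskip
\noindent(F1)\quad $SFH(K)\ne0$ if $K$ is taut, and $SFH(K)\cong\mathbb F$ if $K$ is a product. Disjoint unions give tensor products \cite{Ju1,Ju2}.

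\noindent(F2)\quad Let $S$ be an open decomposing surface. Suppose that, in each component $V$ of $R(K)$, the closed components of the trace are parallel and coherently oriented, and are either nonzero in $H_1(V)$ or oriented as the boundary of the subsurface they bound. Then
$$SFH(K_S)\cong\bigoplus_{\mathfrak s\in O_S}SFH(K,\mathfrak s),$$
where $O_S$ consists of the Spin$^c$ structures represented by a vector field that is nowhere opposite to the normal of $S$ \cite[Theorem 1.3]{Ju2}. If $K_S$ is taut, this sum corresponds to the face of the convex hull of the support of $SFH(K)$ on which $[S]$ is minimal \cite[Section 4]{Ju3}.

\noindent(F3)\quad Glue $T\times I$ to $\gamma$, where $T$ is a connected surface of large genus, and identify the two boundary components of the result. This gives a {\it closure} $Z$ of $K$ containing a connected surface $R$, and
$$SFH(K)\cong HF^+(Z|R)\cong HM(Z|R).$$
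The first isomorphism is due to Lekili \cite{Le}. The second is a case of the isomorphism between Heegaard Floer and monopole Floer homology \cite{KLT}.

\noindent(F4)\quad $\dim SFH(K)$ is unchanged by decomposition along a product disk \cite[Lemma 9.13]{Ju1}, or along a product annulus both of whose boundary curves are nonzero in $H_1(R(K))$; the latter is \cite[Proposition 6.7]{KM} combined with (F3).

\noindent(F5)\quad If $SFH(K,\mathfrak s)\ne0$, then $c_1(\mathfrak s)$ vanishes on every non-separating torus in $K$. This is the adjunction inequality \cite[Theorem 7.1]{OS2}, whose proof applies equally to balanced diagrams.

\subsection{Adding sutures}

Let $a\subset R(K)$ be a homotopically nontrivial simple closed curve. Denote by $K^a$ the result of adding two sutures parallel to $a$, so that the annulus between them changes sign.

\begin{lem}\label{Pair}
If $K$ is balanced, then $\dim SFH(K^a)\ge2\dim SFH(K)$.
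\end{lem}
\begin{proof}
Let $V$ be the component of $R(K)$ containing $a$. Decomposing $K^a$ along a pushoff of $V$ gives $K\sqcup(V\times I)^a$. The second piece decomposes along two product annuli into a product and a solid torus with four longitudinal sutures. So it is taut, and its Floer homology is nonzero. Its first homology relative to $R_-$ is infinite, so the Euler characteristic of its Floer homology is zero \cite{FJR}. Hence the dimension is at least two. Now apply (F2).
\end{proof}

Suppose the closed components of $R(K)$ have genus at least two. Choose a non-separating curve on each of them, and let $K^\sharp$ be the result of adding a pair of sutures along each chosen curve. If $K\in\mathcal S$, then $K^\sharp$ is balanced.

\begin{lem}\label{Excision}
Let $C$ be a closed connected surface of genus at least two. The following hold for every choice of curves.

\noindent{\rm(1)} $\dim SFH((C\times I)^\sharp)=4$.

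\noindent{\rm(2)} If $C$ lies in a balanced manifold $K$ and is nonzero in $H_2(K)$, then
$$\dim SFH((K_C)^\sharp)\le4\dim SFH(K).$$

\noindent{\rm(3)} If $C$ is non-separating in a closed manifold $Y$, then
$$\dim SFH((Y_C)^\sharp)=4\dim HF^+(Y|C).$$
\end{lem}
\begin{proof}
We start with an observation. Let $(Z,R)$ be a closure of a manifold $X^\sharp$, and let $C'$ be a pushoff of a closed component of $R(X)$. Represent $R$ by the copy that contains the complement in $C'$ of the added annulus, and replace this complement by the annulus. We get a connected surface $R'$ of positive genus with
$$[R]=[R']+[C'],\qquad\chi(R)=\chi(R')+\chi(C').$$
By the adjunction inequality, $HM(Z|R)=HM(Z|R\cup C')$.

We use the excision theorem \cite[Theorem 3.1 and Corollary 3.3]{KM}. It says that $HM(\,\cdot\,|\Sigma_1\cup\Sigma_2)$ is unchanged when one cuts along two homologically independent connected surfaces of the same genus at least two and reglues them crosswise, and that $HM(\,\cdot\,|\Sigma_1)$ is unchanged by regluing along $\Sigma_1$. The isomorphisms are induced by cobordisms that are products away from the $\Sigma_i$. So they respect the further restriction imposed by a disjoint surface $R$.

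Put $N=(C\times I)^\sharp$ and $C_0=C\times\{1/2\}$. By the observation, we can reglue along $C_0$ and assume that the two chosen curves are $a\times\{0\}$ and $a\times\{1\}$. Two product annuli parallel to $a\times I$ then split $N$ into a product and a solid torus with six longitudinal sutures. The latter has Floer homology of dimension $4$ \cite[Section 9]{Ju3}, so (1) follows from (F4).

For (2), let $(Z,R)$ be a closure of $K\sqcup N$. In $Z$ the surface $C$ is non-separating, and some loop crosses $C_0$ once and misses $C$. Excision along $C$ and $C_0$ produces a closure $(\widetilde Z,R)$ of $(K_C)^\sharp$. By the observation,
$$HM(\widetilde Z|R)\cong HM(Z|R\cup C\cup C_0)\subset HM(Z|R).$$
The last group has dimension $4\dim SFH(K)$. For (3), apply the same excision to the disjoint union of $Y$ and a closure of $N$. The observation shows that the condition on $C_0$ is automatic, so we get an equality.
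\end{proof}

\subsection{A complexity for taut sutured manifolds}

\begin{defn}
If $K\in\mathcal S$ and $R(K)$ has $n$ closed components, put
$$\rho(K)=2^{-n}\dim SFH(K^\sharp),$$
and put $\rho(\emptyset)=1$. A {\it level surface} in $K$ is a surface without torus components which gives a taut decomposition, and whose boundary consists of $m$ parallel copies of every suture for some $m\ge0$.
\end{defn}

\begin{prop}\label{Rho}
The number $\rho(K)$ does not depend on the chosen curves, and $\rho(K)\ge1$. Suppose $S$ gives a taut decomposition of $K$, and is one of the following:

\noindent{\rm(a)} an open surface with standard trace;

\noindent{\rm(b)} a product disk or product annulus whose boundary is nonzero in $H_1(\partial K)$;

\noindent{\rm(c)} a level surface.

\noindent Then $K_S\in\mathcal S$ and $\rho(K_S)\le\rho(K)$. In case {\rm(a)}, if the chosen curves are parallel to the trace on the components that it meets, then
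\begin{equation}\label{Outer}
\rho(K_S)\le2^{-n}\sum_{\mathfrak s\in O_S}\dim SFH(K^\sharp,\mathfrak s).
\end{equation}
\end{prop}
\begin{proof}
Apply Lemma~\ref{Excision}(2) to $K^\sharp$ and a pushoff $C$ of a closed component of $R(K)$. Cutting along $C$ gives $(C\times I)^\sharp$ and a copy of $K^\sharp$ in which the curve on this component is arbitrary. By Lemma~\ref{Excision}(1), changing the curve cannot increase the dimension. By symmetry it does not change it.

In cases (a) and (b), choose the curves disjoint from $S$, and parallel to the trace where the trace is non-separating. For an annulus in case (b), at least one boundary curve is nonzero in $H_1(R(K^\sharp))$, and we orient the annulus so that the other satisfies the hypothesis of (F2). Thus (F2) applies to $S\subset K^\sharp$.

Every component of $R(K_S)$ that meets a copy of $S$ is adjacent to a suture. So the closed components of $R(K_S)$ are those of $R(K)$ which miss $S$, and $(K^\sharp)_S$ is $(K_S)^\sharp$ with one extra pair of sutures for each closed component met by $S$. Lemma~\ref{Pair} and (F2) now give (\ref{Outer}), and the same inequality in case (b). In case (c), decompose first along the open components, and then apply Lemma~\ref{Excision}(2) to the closed components one at a time.

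Finally, $\rho(K)\ge1$ when $n=0$, by (F1). If $n>0$, Lemma~\ref{Classes}, (G2) and (G1) give a decomposition of type (a) which lowers $n$. The inequality follows by induction.
\end{proof}

\section{Halving the Floer homology}

\begin{defn}
A manifold $K\in\mathcal S$ is {\it prime} if every component of negative Euler characteristic of every level surface cobounds a product sutured manifold with a component of $R(K)$. It is {\it reduced} if every product disk and product annulus has null-homologous boundary in $\partial K$.
\end{defn}

These conditions differ slightly from those in \cite{Ju3}. Both can be checked on each component of $K$ separately.

\begin{lem}\label{Reduce}
Finitely many decompositions along level surfaces make any $K\in\mathcal S$ prime. Finitely many further decompositions of type {\rm(b)} make it both prime and reduced.
\end{lem}
\begin{proof}
If $K$ is not prime, decompose along a level surface which shows this, and repeat. The surfaces used are disjoint and incompressible in $K$, and each contributes a new parallelism class of components. So the process stops, by Haken finiteness.

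Surfaces of type (b) are non-separating, so they do not change the number of components of $K$. This number bounds $\chi(R_+)$, which is increased by a disk and unchanged by an annulus. Hence only finitely many disks occur. Between two disks, the annuli are disjoint, incompressible and pairwise non-parallel, so they are finite in number too.

It remains to check that $K_A$ is prime when $K$ is prime and $A$ has type (b). Let $H$ be a level surface in $K_A$. Join its sheets across $A$ and discard any tori. By (G1) the result is a level surface in $K$. A component $H_0$ of $H$ with $\chi(H_0)<0$ lies in a component of negative Euler characteristic, which cuts off a product $\Pi\subset K$. The intersection $A\cap\Pi$ is empty, a product disk, or an incompressible product annulus in $\Pi$, so it can be made vertical. Thus $H_0$ cuts off a product in $K_A$.
\end{proof}

\begin{lem}\label{Level}
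Let $G\in\mathcal S$ be connected and not a ball. Suppose $H\subset G$ has no sphere or disk components, $\partial H$ consists of coherently oriented copies of sutures, and for some $m>0$
$$[H]=m[R_+]\in H_2(G,\gamma),\qquad\chi(H)=m\chi(R_+).$$
Then the components of $H$ other than tori form a level surface.
\end{lem}
\begin{proof}
The union of $H$ and $R_+$ is norm minimizing, and hence so is any union of its components. The components with $\chi<0$ are therefore incompressible. The annuli are incompressible because the sutures are essential in $G$. So cutting along the non-torus components gives an irreducible manifold with incompressible $R$. A surface of smaller norm homologous to its $R_+$ would give such a surface in $G$, which is impossible. The same holds for $R_-$.
\end{proof}

\begin{prop}\label{Halve}
Let $G\in\mathcal S$ be connected, prime, reduced and not a ball. Let $\alpha\in H^1(G)$ be nonzero on $\partial G$, and let $\omega$ be standard and dual to $\alpha|_{R(G)}$. Then there are open surfaces $S_1,S_2$, with traces $\omega,-\omega$, which give taut decompositions, such that no Spin$^c$ structure in the support of $SFH(G^\sharp)$ lies in $O_{S_1}\cap O_{S_2}$. In particular,
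$$\rho(G_{S_1})+\rho(G_{S_2})\le\rho(G).$$
Up to adding non-separating tori, $S_1$ and $S_2$ are dual to $\alpha$ and $-\alpha$.
\end{prop}
\begin{proof}
\noindent{\bf Step 1.}\quad{\sl Choose the surfaces}

Apply (G2) to $\pm\alpha$. After taking oriented sums with copies of $R_+$, we may assume that each boundary arc in $\gamma$ winds monotonically in the direction of the suture. The closed components of genus at least two form a level surface, so they are parallel into $\partial G$. These and the separating tori vanish in $H_2(G,\partial G)$, and we discard them. Call the remaining surfaces $\overline S_1,\overline S_2$, and let $S_i$ be $\overline S_i$ without its tori. Choose the curves defining $G^\sharp$ parallel to $\omega$.

By (\ref{Outer}), the inequality follows from the statement about Spin$^c$ structures. So suppose that $\mathfrak s\in O_{S_1}\cap O_{S_2}$ and $SFH(G^\sharp,\mathfrak s)\ne0$.

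\medskip
\noindent{\bf Step 2.}\quad{\sl Add the two surfaces}

Since the $\overline S_i$ are incompressible, we may assume that no circle of $\overline S_1\cap\overline S_2$ bounds a disk in either. Glue the two surfaces along $\omega$, push the seam slightly into the interior, and resolve the double curves according to the orientations. The result is an embedded surface $D$ whose boundary consists of coherently oriented copies of sutures.

The seam and the double curves cut $D$ into {\it patches}. The corners of a patch are the endpoints of the cutting arcs. No patch is a disk without corners. Nor is any patch a disk with two corners, for then some cutting arc would have both ends on one component of $\gamma$. An arc of $\omega$ does not, as $\omega$ is standard. A double arc does not either, since its ends have opposite signs as points of $\partial\overline S_1\cap\partial\overline S_2$, whereas all such points on one component of $\gamma$ have the same sign. Thus each patch has nonpositive {\it index}, defined as
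$$\chi-\tfrac14(\text{number of corners}).$$
The indices of the patches in a component of $D$ add up to its Euler characteristic. In particular, $D$ has no spheres or disks.

Let $e$ be the Euler class of the plane field of $\mathfrak s$, relative to the section over $\gamma$ tangent to the sutures. Then $e(V)=\chi(V)$ for every component $V$ of $R(G)$. As $\mathfrak s\in O_{S_i}$, the plane field is isomorphic over $S_i$ to $TS_i$, by an isomorphism that is standard along $\partial S_i$. By (F5), $e$ vanishes on the tori. Adding up, we get $e(D)=\chi(D)$.

The class of $D$ vanishes in $H_2(G,\partial G)$. So in $H_2(G,\gamma)$ it is a combination $\sum w_V[V]$ of components of $R(G)$, and $\chi(D)=\sum w_V\chi(V)$. For large $w$, add $w-w_V$ pushoffs of each $V$ to $D$. The resulting surface satisfies Lemma~\ref{Level} with $m=2w$. Since $G$ is prime, each component of $D$ with $\chi<0$ cuts off a product.

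\medskip
\noindent{\bf Step 3.}\quad{\sl Represent $\alpha$ by disks, annuli and tori}

The manifold $G$ is not a product, because it is reduced and is not a ball. So any two of the products just found are nested or disjoint. Removing all of them leaves a smaller copy $G_0$ of $G$.

The surface $\overline S_1$ is recovered from its patches in $D$ by inserting a band, either an annulus or a rectangle, along each double curve and each component of $\omega$. Thus $\overline S_1\cap G_0$ consists of bands and of patches lying in annulus or torus components of $D$. All these pieces have index zero. Hence each component of $\overline S_1\cap G_0$ is a torus, a product disk, or an annulus whose boundary curves lie in $R(G_0)$ or in $\gamma$.

Identify $G_0$ with $G$. As $\alpha$ is nonzero on $\partial G$, some component $A$ has $[\partial A]\ne0$ in $H_1(\partial G)$. Since $G$ is reduced, $A$ is an annulus and cannot be isotoped to a product annulus. So both of its boundary curves $a,b$ lie in, say, $R_+$, and neither is parallel to a suture. Both are essential, since $R_+$ is incompressible and $[\partial A]\ne0$.

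\medskip
\noindent{\bf Step 4.}\quad{\sl Rule out the annulus}

Let $X$ be a regular neighbourhood of $R_+\cup A$, let $X_0$ be its component containing $A$, and let $H$ be the frontier of $X$. Then $H$ consists of two copies of $A$ and the pieces of $R_+-(a\cup b)$. It is homologous to $R_+$ and has the same Euler characteristic.

A component of $H$ containing a copy of $A$ has $\chi<0$. Otherwise all its pieces from $R_+$ would be annuli joining $a$ to $b$. If it contained one copy of $A$, this would give $[\partial A]=0$; if it contained both, $R_+$ would have a torus component. By Lemma~\ref{Level}, each such component cuts off a product. This product does not contain $A$, because an incompressible annulus in a product with both ends on the top is parallel into the top. It follows that $G$ is obtained from $X_0$ by adding collars along $H$.

Now $A$ is isotopic in $X_0$ to the union of a copy of $A$ in $H$ and two vertical annuli, which are parallel to $a\times I$ and $b\times I$ in the collar of $R_+$. These two annuli extend to product annuli in $G$, and the sum of their boundary classes is $[\partial A]\ne0$. This contradicts the assumption that $G$ is reduced.
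\end{proof}

\section{Noncompact product regions}

We build foliations starting from the leaves of lowest depth. The regions that remain to be filled have the following form.

\begin{defn}
An {\it extension} of $K\in\mathcal S$ is a manifold
$$W=K\cup(P\times I),$$
where $P$ is a surface with compact boundary, possibly noncompact or disconnected, and $\partial P\times I$ is identified with $\gamma(K)$. Thus $\partial W=R_+(W)\sqcup R_-(W)$. We call $K$ the {\it core}, and always absorb its ball components into $P\times I$. The extension is {\it regular} if every compact component of $P$ has $\chi\le0$, and {\it good} if every compact component of $P$ has $\chi<0$.

A foliation of $W$ is {\it adapted} if it is tangent to $\partial W$ with the given coorientation, is transverse to the $I$--fibres of $P\times I$, and has no torus leaves. Let $\delta(W)$ be the infimum of those $d$ for which some adapted foliation has closed saturated sets
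$$\partial W\subset\Lambda_0\subset\cdots\subset\Lambda_d=W$$
such that each leaf in $\Lambda_j-\Lambda_{j-1}$ is a closed subset of $W-\Lambda_{j-1}$. Here $\Lambda_{-1}=\emptyset$.
\end{defn}

If $W$ is good, then $\partial W$ contains no tori. If $W$ is regular, then $\partial W$ is incompressible and $K$ is $\pi_1$--injective in $W$, because the gluing annuli are incompressible on both sides. In the rest of this section we assume that $\partial W$ contains no tori.

\begin{construction}\label{Spiral}
This is Gabai's spiralling construction \cite{G1}, carried out along a whole surface at once. Let $S$ be a decomposing surface for $K$, possibly empty, with $K_S\in\mathcal S$. Push the circles of $\partial S\cap\gamma$ into $R_+(K)$. Suppose $S$ extends to a properly embedded oriented surface $\widehat S=S\cup(\eta\times I)$, where $\eta\subset P$ is a $1$--manifold.

Attach collars $R_+(W)\times[0,\infty]$ and $R_-(W)\times[-\infty,0]$ to $W$, and extend $\widehat S$ vertically through their finite parts. Let $L$ be the oriented sum of this surface with the copies of $R_\pm(W)$ at the nonzero integers. After tilting the vertical parts, $L$ is transverse to the vertical intervals outside $K$. It is properly embedded in the interior of the enlarged manifold, which we identify with $W$.

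Let $W'$ be the result of cutting this interior along $L$. It consists of a copy of $K_S$ and an interval bundle $P'\times I$, so it is an extension of $K_S$. The surface $P'$ is assembled from {\it pieces}, each with an integer {\it height}. There is a copy of every component of $P-\eta$ at every height, of $R_+(K)-\partial S$ at every positive height, and of $R_-(K)-\partial S$ at every negative height. The core has height zero. Crossing $\widehat S$ changes the height by one, with the sign determined by the orientation. In particular, crossing one of the pushed circles towards $\gamma$ raises the height. We have
\begin{equation}\label{PlusOne}
\delta(W)\le\delta(W')+1.
\end{equation}
Indeed, take an adapted foliation of $W'$, reglue along $L$, and add the components of $\partial W$ as leaves. Near $\partial W$ all leaves are locally graphs over $\partial W$, so this is a $C^0$ foliation, and it is adapted. Take $\Lambda_0=\partial W$, and let $\Lambda_{j+1}$ be the union of $\partial W$ with the image of the $j$th set of $W'$.
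\end{construction}

\begin{lem}\label{Unwrap}
Let $W=G\cup(P\times I)$ be regular, and suppose $P$ has no closed components. Then $G$ has a good extension $W'=G\cup(P'\times I)$ with $\delta(W)\le\delta(W')+1$. If $R(G)$ is planar, then $P'$ has no compact components.
\end{lem}
\begin{proof}
Let $c_1,\dots,c_s$ be the sutures of $G$. Apply Construction~\ref{Spiral} with $S=\emptyset$. Let $\eta$ consist of $10^i$ parallel copies of $c_i$ near $\partial P$, for each $i$, together with one non-separating curve in each compact component of $P$ of positive genus. Orient the copies of $c_i$ so that passing from $R(G)$ to $P$ across $c_i$ raises the height by $10^i$. We ignore the annuli between parallel copies.

Let $Q$ be a compact component of $P'$. Its pieces have $\chi\le0$ and are glued along circles. So it suffices to show that $Q$ contains a copy of a component of $R(G)$ of positive genus. Suppose it does not.

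A piece over a noncompact component of $P$ would give a proper ray in $Q$. A piece over a compact component of positive genus would give pieces at infinitely many heights. Hence every piece of $Q$ is a copy of a compact planar component of $P$ or $R(G)$, and has at least two boundary circles.

Let $i$ be the largest index for which a copy of $c_i$ lies in $Q$, possibly in $\partial Q$. The heights on the two sides of this copy differ by $10^i$, and a side that is not in $Q$ is the core, at height zero. Choose a piece $u$ of $Q$ whose height $j$ has the largest absolute value. Then $|j|\ge10^i/2$. We treat $j>0$; the other case is symmetric, with $R_-$ in place of $R_+$.

Let $\Gamma$ be the graph whose vertices are the components of $P$ and of $R_+(G)$, and whose edges are the sutures. Let $v$ be the vertex under $u$. Delete the edge $c_i$, and let $\Gamma_0$ be the component containing $v$. No copy of $c_h$ with $h>i$ lies in $Q$, and
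$$2(10+10^2+\cdots+10^{i-1})<10^i/2.$$
By induction on its length, every path in $\Gamma_0$ that starts at $v$ and uses each edge at most twice therefore lifts to a path in $Q$ that starts at $u$ and stays at positive height. In particular, every vertex of $\Gamma_0$ has valence at least two in $\Gamma$.

If $\Gamma_0$ contained the end of $c_i$ in $R_+(G)$, we could go there and cross $c_i$, reaching a height greater than $j$. So at most one vertex of $\Gamma_0$ has valence less than two in $\Gamma_0$, and that vertex has valence one. It follows that $\Gamma_0$ contains an embedded cycle. The change of height around the cycle is a signed sum of distinct powers of $10$, so it is nonzero. Go from $v$ to the cycle, around it in the direction that raises the height, and back to $v$. This again reaches a height greater than $j$, a contradiction.
\end{proof}

\begin{lem}\label{Extend}
Let $W=G\cup(P\times I)$ be regular, and let $S\subset G$ be an open surface with standard trace which gives a taut decomposition. Suppose that the trace has no arcs, or that $P$ has no compact components. Then $G_S$ has a regular extension $W'$ with $\delta(W)\le\delta(W')+1$. If $W$ is good, so is $W'$.
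\end{lem}
\begin{proof}
If there are no arcs, take $\eta=\emptyset$. Otherwise let $\eta$ consist of disjoint proper rays starting at the points where $\partial S$ crosses the sutures. Apply Construction~\ref{Spiral}, and let $Q$ be a compact component of $P'$.

Consider a piece of $Q$ lying over a component $V$ of $R(G)$. If $V$ is closed and meets $S$, we can cross the trace repeatedly in the direction that increases the absolute height. This contradicts compactness. If $V$ is closed and misses $S$, then $Q$ is a copy of $V$. If $V$ has boundary, then, because the trace is standard, we can reach $\partial V$ without decreasing the absolute height, and so enter a piece over $P$.

Thus either $Q$ is a closed surface of genus at least two, or it contains a piece over a component $P_0$ of $P$. In the second case $P_0$ is compact, since a proper ray in $P_0$ would lift to $Q$. So there are no arcs, and $Q$ contains a copy of $P_0$. All pieces then have $\chi\le0$ and are glued along circles, so $\chi(Q)\le\chi(P_0)$.

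Finally, if there are no arcs then $R(G_S)$ contains no disks, so $G_S$ has no ball components. If there are arcs, any balls are absorbed into noncompact components of $P'$.
\end{proof}

\section{Proof of the main theorem}

\begin{prop}\label{Induction}
If $W$ is a good extension of $K\in\mathcal S$, then
$$\delta(W)\le2\lfloor\log_2\rho(K)\rfloor.$$
\end{prop}
\begin{proof}
We use induction on $\lfloor\log_2\rho(K)\rfloor$, which is nonnegative by Proposition~\ref{Rho}. None of the four steps below increases $\rho$ of the core.

\medskip
\noindent{\bf Step 1.}\quad{\sl Make the core prime}

A level surface with $m$ copies of each suture extends over $P\times I$ by $m$ parallel copies of $P$. Cutting $W$ along the extended surface gives a good extension of the decomposed core. An adapted foliation of the result reglues to one of $W$, with the same $d$. By Lemma~\ref{Reduce}, we may therefore assume that $K$ is prime.

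\medskip
\noindent{\bf Step 2.}\quad{\sl Make the core reduced}

Decompose $K$ along product disks and annuli as in Lemma~\ref{Reduce}, and transfer their neighbourhoods and any ball components to the product region. This expresses the same $W$ as an extension of a prime and reduced core $G$. A foliation adapted to the new description is adapted to the old one.

The new extension need not be good, but it is regular. Indeed, $\partial W$ contains no spheres, and the sutures of $G$ are essential in $G$, hence in $K$ and in $W$, so they do not bound disks in $P$. Closed components of $P$ give product components of $W$, which we foliate as products and set aside. If $G=\emptyset$, then $W$ is a product and $\delta(W)=0$. So assume $G\ne\emptyset$.

\medskip
\noindent{\bf Step 3.}\quad{\sl Unwrap the product regions}

Lemma~\ref{Unwrap} gives a good extension $W'$ of $G$ with $\delta(W)\le\delta(W')+1$.

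\medskip
\noindent{\bf Step 4.}\quad{\sl Halve $\rho$}

If some component of $R(G)$ has positive genus, choose $\alpha$ as in Lemma~\ref{Classes}, with a trace consisting of closed curves. Otherwise the product region of $W'$ has no compact components, and we choose any $\alpha$ that is nonzero on the boundary. In both cases we may take $\alpha$ to be supported on one component of $G$.

By Proposition~\ref{Halve}, one of $S_1,S_2$, call it $S$, satisfies
$$1\le\rho(G_S)\le\rho(G)/2\le\rho(K)/2.$$
Lemma~\ref{Extend} gives a good extension $W''$ of $G_S$ with $\delta(W)\le\delta(W'')+2$. The inductive hypothesis applies to $W''$. When $\rho(K)<2$ the displayed inequality is impossible, so $G=\emptyset$; this is the base of the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Since $r\ne0$, the surface $F$ is non-separating, and it is norm minimizing by the adjunction inequality. So $M=Y_F$ lies in $\mathcal S$, and $\rho(M)=r$ by Lemma~\ref{Excision}(3). Apply Proposition~\ref{Induction} to $W=M$, with $P=\emptyset$, and reglue along $F$. We get a foliation of $Y$ in which $F$ is a leaf. The leaves in $\Lambda_j$ have depth at most $j$, so the depth is at most $2\lfloor\log_2r\rfloor$. The foliation has no torus leaves, so it is taut \cite{Go}.

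Now suppose $\pi_1(Y)$ contains no $\mathbb Z\oplus\mathbb Z$. Regular extensions have incompressible boundary. So as long as all the extensions in the argument are regular, their cores and boundary components are $\pi_1$--injective in $Y$. In particular no torus boundary components occur, and we may work with regular extensions in place of good ones.

Put $f(\rho)=2+2\log_3(\rho/2)$. We show by induction that, after Steps 1 and 2, either $G=\emptyset$ or $\delta(W)\le f(\rho(G))$. If $G\ne\emptyset$, then $\rho(G)\ge2$ by Proposition~\ref{Halve}, so $f(\rho(G))\ge2$. This covers the situation in which the next core is empty. There are three cases.

If $R(G)$ is not planar, skip Step 3. Lemma~\ref{Extend} still applies, so $\rho$ is halved at the cost of one unit of depth. This suffices because $1+f(\rho/2)\le f(\rho)$.

If all components of $G$ are solid tori, perform Step 3 and then apply Lemma~\ref{Extend} to a meridian disk of each component. Only balls remain, so $\delta(W)\le2$.

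Otherwise $R(G)$ is planar, and some component $G_1$ has boundary of total genus at least two. Identify $\mathrm{Spin}^c(G_1)$ with $H_1(G_1)$, and let $\Delta\subset H_1(G_1;\mathbb R)$ be the convex hull of the support of $SFH(G_1)$. There are no non-separating tori in $G_1$. So by Proposition~\ref{Halve} and (F2), every integral class that is nonzero on $\partial G_1$ is nonconstant on $\Delta$. The classes vanishing on $\partial G_1$ form a subspace of codimension at least two. Hence $\dim\Delta\ge2$, and $\Delta$ has at least three vertices. One vertex carries at most a third of the dimension. Choose $\alpha$, nonzero on $\partial G_1$, whose minimum on $\Delta$ is attained only at that vertex. Steps 3 and 4, with the surface dual to $\alpha$, divide $\rho$ by at least three at the cost of two units of depth. This suffices because $2+f(\rho/3)=f(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Sutured}]
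We may assume that no component of $M$ is a ball. Let $P$ be a union of half-open annuli, one for each suture. Apply Proposition~\ref{Induction} and restrict the foliation to $M$. The restriction has depth at most $2k$ and is transverse to the intervals in $\gamma$.

Every leaf that meets $\gamma$ lies on a transverse arc from $R_-$ to $R_+$. If some other leaf did not, there would be a dead-end component disjoint from $\gamma$. Its boundary would consist of torus leaves \cite{Go}, and there are none. So the foliation is taut.

The condition $H_2=0$ is preserved by decomposition along open surfaces. Under it, no closed level surfaces or non-separating tori occur. The proof then uses only (F1) and (F2), which hold over any field.
\end{proof}

\section{Manifolds of large depth}

In this section we prove Theorem~\ref{Examples}. The idea of forcing large depth by iterating a satellite operation is due to Cantwell and Conlon \cite{CC2}. Our operation is chosen so that each iteration adds two to the depth.

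\subsection{The examples and their Floer homology}

Let $E$ be the exterior of the right-handed trefoil, with meridian $\mu$, longitude $\lambda$ and fibre $\Sigma$. From a collar of $\partial E$, remove a neighbourhood of a curve parallel to $\lambda$. What remains is the union of a smaller copy $E'$ of $E$ and a manifold
$$B=(\text{pair of pants})\times S^1,$$
whose circle fibre $f$ is parallel to $\lambda$. Let $m$ be the meridian of the removed curve. Filling along $m\pm f$ gives back $E$, with a twist on the boundary. Fix $\varepsilon=\pm1$ so that filling along $m+\varepsilon f$ turns $\mu$ into $\mu+\lambda$.

Let $X_0$ be a solid torus, and define
$$X_{n+1}=E'\cup B\cup X_n$$
as follows. For $n=0$, glue the meridian of $X_0$ to $2m+\varepsilon f$. For $n\ge1$ we have $\partial X_n=\partial E$, and we glue $\mu$ to $f$ and $\lambda$ to $\pm m$. Let $c_n\subset\partial X_n$ be the slope glued to $f$. Thus $c_0$ represents twice the core of $X_0$, and $c_n=\mu$ for $n\ge1$. By induction, $H_1(X_n;\mathbb Q)\cong\mathbb Q$ is generated by $c_n$. In particular, every closed surface in $X_n$ is null-homologous.

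Let $J_n$ be the core of the filling of $X_{n+1}$ along $\mu$. The fibre $\Sigma\subset E'$ extends across $B$ by a vertical annulus to a genus one Seifert surface of $J_n$. Let $Y_n=X_{n+1}\cup E$, glued so that the longitudes agree. Let $F$ be the union of this Seifert surface and a fibre of $E$.

\begin{proof}[Proof of Theorem~\ref{Examples}(1)]
Give $X_n$ two sutures of slope $c_n$, and put $r_n=\dim SFH(X_n)$. This sutured manifold is taut, so $r_n>0$. Cutting $X_{n+1}$ along the Seifert surface gives $X_n$ with $\Sigma\times I$ attached to one suture. Cutting $Y_n$ along $F$ gives $X_n$ with a copy of $\Sigma\times I$ attached to each suture.

A copy of $\Sigma\times I$ can be removed by decomposing along a non-separating vertical annulus and then along product disks. So (F4) and \cite[Theorem 1.5]{Ju2} give $\dim\widehat{HFK}(J_n,1)=r_n$. For $Y_n$, take the curves defining $((Y_n)_F)^\sharp$ to be $a\times\{0\}$ and $a\times\{1\}$ in one copy of $\Sigma\times I$. As in Lemma~\ref{Excision}(1), its Floer homology has dimension $4r_n$. Lemma~\ref{Excision}(3) then gives $\dim HF^+(Y_n,[F],1)=r_n$.

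We have $r_0=2$ by \cite[Section 9]{Ju3}. The slopes $m$, $m+\varepsilon f$ and $2m+\varepsilon f$ are pairwise at distance one. By the surgery exact triangle, $r_1$ is at most the sum of the dimensions of $SFH$ for $E$ with two sutures of slope $\mu$ and for $E$ with two sutures of slope $\mu+\lambda$. These are the knot Floer homologies of the trefoil and of the core of its $+1$ surgery. Both have dimension three, the second by \cite[Theorem 11.26]{LOT1}. Hence $r_1\le6$.

For $n\ge1$, the manifold $X_{n+1}$ is obtained from $X_n$ by attaching a fixed bordered manifold. By the pairing theorems \cite{LOT1,LOT2}, the number of generators needed for $\widehat{CFD}(X_n)$ grows at most exponentially. Pairing with a fixed module computes $SFH(X_n)$, so $r_n\le C^{n+1}$ for some $C$.
\end{proof}

\subsection{Essential surfaces}

\begin{lem}\label{Slopes}
{\rm(1)} No essential surface in $X_n$ has boundary slope $c_n$.

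\noindent{\rm(2)} Let $S\subset X_{n+1}$ be a nonempty open essential surface with boundary slope $\lambda$. After an isotopy, $S$ misses $X_n$, meets $E'$ in fibres, and meets $B$ in vertical annuli. Moreover, $c_n$ is parallel, in the complement of $S$, to the core of one of these annuli.
\end{lem}
\begin{proof}
Assertion (1) is clear for $n=0$. Give the slope $p\mu+q\lambda$ the coordinate $x=q/p$. We show that, for $n\ge1$, every boundary slope of $X_n$ has $x=\infty$ or has odd numerator in lowest terms. This excludes $c_n$, which has $x=0$.

An essential surface in $X_{n+1}$ can be isotoped to meet $E'$, $B$ and $X_n$ in essential surfaces. If it is vertical in $B$, its boundary slope has $x=\infty$. If it is horizontal in $B$, it meets $E'$ in cabling annuli, which have $x=1/6$. Let its slope on $\partial X_n$ be $pm+qf$. The homology relation in $B$ shows that its slope on $\partial X_{n+1}$ has
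$$x=\tfrac16-\varepsilon q/p.$$
For $n=0$ this is $-1/3$. For $n\ge1$ we have $q/p=\pm1/x'$, where $x'$ is the coordinate of a boundary slope of $X_n$. By induction $q/p$ has odd denominator. So $x$ has even denominator, and hence odd numerator.

In (2), the surface is vertical in $B$. It misses $X_n$ by (1), and the only essential surfaces of slope $\lambda$ in $E'$ are fibres. The component of $B-S$ adjacent to $X_n$ is bounded by at least one vertical annulus, and $c_n=f$ is parallel to its core.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{Examples}(2)]
Let $Z$ be $Y_n$ or $X_{n+1}$, and consider a taut foliation of $Z$ of finite depth, transverse to $\partial Z$. By Novikov's theorem the leaves are $\pi_1$--injective, and their lifts separate the universal cover. By tautness no compact leaf separates $Z$. In particular, no closed leaf lies in any $X_i$.

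Let $\Lambda_j$ be the union of the leaves of depth at most $j$, with $\Lambda_{-1}=\emptyset$. We use the standard structure theory of such foliations \cite{Di,CC1}. The set $\Lambda_j$ is closed. Each component $U$ of $Z-\Lambda_{j-1}$ contains a finite union $L$ of leaves of $\Lambda_j$, properly embedded in $U$, such that every component of $U-L$ is either a component of $Z-\Lambda_j$ or the interior of an $I$--bundle over a leaf. If $U\subset\Lambda_j$, the leaves in $U$ are the fibres of a fibration over $\mathbb R$ or $S^1$.

Say that $X_i$ is {\it at stage $j$} if it can be isotoped into a component $U$ of $Z-\Lambda_{j-1}$, and $c_i$ is freely homotopic to a loop in a leaf. Say that it is {\it hidden at stage $j$} if, moreover, $c_i$ is parallel in the completion of $U$ to a simple closed curve that bounds a compact subsurface of a boundary leaf.

Whenever we place $X_i$ in a component of $U-L$ below, that component is not an $I$--bundle. For $i\ge1$, the reason is that $\pi_1(X_i)$ is nonabelian and contains $\mathbb Z\oplus\mathbb Z$. For $i=0$, the curve $c_0$ will be parallel to a simple closed curve in a boundary leaf, while $c_0$ is a square; an essential simple closed curve in an orientable surface is never a square.

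\medskip
\noindent{\bf Claim 1.} $X_n$ is hidden at stage $1$.

Take $U=Z$, so that $L$ is a nonempty union of compact non-separating leaves. After an isotopy, $L$ meets $X_{n+1}$ in an open essential surface. Its slope is $\lambda$, for homological reasons, so Lemma~\ref{Slopes}(2) applies. If $Z=X_{n+1}$, every annulus of $L\cap B$ has an end on $E'$, since otherwise it would be a separating leaf. If $Z=Y_n$, every such annulus has an end on $E'$ or on $E$. In either case it is attached to a copy of $\Sigma$, so its core bounds in the leaf.

\medskip
\noindent{\bf Claim 2.} Suppose $i\ge1$ and $X_i$ is at stage $j$. Then either $X_i$ is at stage $j+1$, or $X_{i-1}$ is hidden at stage $j+1$. If $X_i$ is hidden at stage $j$, the first alternative holds.

Isotope $X_i$ in $U$ to minimize the number of curves in $L\cap\partial X_i$. If $L$ misses $X_i$, the first alternative holds. Otherwise $L\cap X_i$ is essential, and its slope is not $c_i$, by Lemma~\ref{Slopes}(1). By minimality, a lift of $c_i$ to the universal cover crosses a sequence of distinct leaves $\ell_t$, $t\in\mathbb Z$, covering leaves of $L$. Each separates its two neighbours, and the deck transformation $c_i$ shifts the sequence.

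This deck transformation also preserves some leaf $\ell$, because $c_i$ is homotopic into a leaf. So $\ell$ lies beyond one end of the sequence, and a compact path from $\ell_0$ to $\ell$ crosses, say, all $\ell_t$ with $t\ge0$. The crossing points accumulate. Hence a single transversal meets $\ell_t$ and $\ell_{t'}$ with $t'-t$ arbitrarily large. It also crosses all the leaves between them, in order. By periodicity, all the $\ell_t$ are cooriented in the same direction along the lift of $c_i$.

Thus the curves of $L\cap\partial X_i$ are coherently oriented. The algebraic intersection number of $c_i$ with $L$ is then nonzero. So $c_i$ is not null-homologous in $U$, and $X_i$ is not hidden. Also, every component of $L\cap X_i$ is non-separating and has slope $\lambda$. As in Claim 1, Lemma~\ref{Slopes}(2) shows that $X_{i-1}$ is hidden at stage $j+1$.

\medskip
\noindent{\bf Claim 3.} If $X_0$ is hidden at stage $j$, then the depth is at least $j+1$.

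Otherwise $U\subset\Lambda_j$, so $U$ fibres over $\mathbb R$ or $S^1$. As $c_0$ is null-homologous in $U$, both $c_0$ and the core of $X_0$ have degree zero over the base. The simple closed curve parallel to $c_0$ in the boundary leaf therefore has trivial holonomy on the side of $U$, and lifts to a simple closed curve in a nearby fibre. The fundamental group of the fibre is normal in $\pi_1(U)$ and contains the core of $X_0$. So this essential simple closed curve is a square in the fibre, a contradiction.

\medskip
Since the depth is finite, Claims 1 and 2 show that $X_n,X_{n-1},\dots,X_0$ are hidden at stages that start at $1$ and increase by at least two each time. So $X_0$ is hidden at some stage $j\ge2n+1$. By Claim 3, the depth is at least $2n+2$.
\end{proof}

\begin{thebibliography}{LOT2}

\bibitem{AZ}{\bf I. Agol, Y. Zhang}, {\it Guts in sutured decompositions and the Thurston norm}, arXiv:2203.12095

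\bibitem{AFJ}{\bf I. Altman, S. Friedl, A. Juh\'asz}, {\it Sutured Floer homology, fibrations, and taut depth one foliations}, arXiv:1312.0823

\bibitem{BS}{\bf J. Baldwin, S. Sivek}, {\it Floer homology and non-fibered knot detection}, arXiv:2208.03307

\bibitem{CC1}{\bf J. Cantwell, L. Conlon}, {\it Poincar\'e--Bendixson theory for leaves of codimension one}, Trans. Amer. Math. Soc. 265 (1981), 181--209

\bibitem{CC2}{\bf J. Cantwell, L. Conlon}, {\it Depth of knots}, Topology Appl. 42 (1991), 277--289

\bibitem{Di}{\bf P. Dippolito}, {\it Codimension one foliations of closed manifolds}, Ann. of Math. (2) 107 (1978), 403--453

\bibitem{FJR}{\bf S. Friedl, A. Juh\'asz, J. Rasmussen}, {\it The decategorification of sutured Floer homology}, J. Topol. 4 (2011), 431--478

\bibitem{G1}{\bf D. Gabai}, {\it Foliations and the topology of $3$--manifolds}, J. Differential Geom. 18 (1983), 445--503

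\bibitem{G2}{\bf D. Gabai}, {\it Foliations and the topology of $3$--manifolds II}, J. Differential Geom. 26 (1987), 461--478

\bibitem{Gh}{\bf P. Ghiggini}, {\it Knot Floer homology detects genus-one fibred knots}, Amer. J. Math. 130 (2008), 1151--1169

\bibitem{Go}{\bf S. Goodman}, {\it Closed leaves in foliated $3$--manifolds}, Comment. Math. Helv. 50 (1975), 383--388

\bibitem{Ju1}{\bf A. Juh\'asz}, {\it Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. 6 (2006), 1429--1457

\bibitem{Ju2}{\bf A. Juh\'asz}, {\it Floer homology and surface decompositions}, Geom. Topol. 12 (2008), 299--350

\bibitem{Ju3}{\bf A. Juh\'asz}, {\it The sutured Floer homology polytope and taut depth-one foliations}, Geom. Topol. 14 (2010), 1303--1354

\bibitem{KM}{\bf P. Kronheimer, T. Mrowka}, {\it Knots, sutures, and excision}, J. Differential Geom. 84 (2010), 301--364

\bibitem{KLT}{\bf \c C. Kutluhan, Y.-J. Lee, C. Taubes}, {\it HF\,$=$\,HM, I--V}, Geom. Topol. 24 (2020)

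\bibitem{Le}{\bf Y. Lekili}, {\it Heegaard Floer homology of broken fibrations over the circle}, Adv. Math. 244 (2013), 268--302

\bibitem{Li}{\bf Z. Li}, {\it Instanton and the depth of taut foliations}, arXiv:2003.02891

\bibitem{LY}{\bf Z. Li, F. Ye}, {\it The guts of nearly fibered knots}, arXiv:2208.05382

\bibitem{LOT1}{\bf R. Lipshitz, P. Ozsv\'ath, D. Thurston}, {\it Bordered Heegaard Floer homology}, Mem. Amer. Math. Soc. 254 (2018), no. 1216

\bibitem{LOT2}{\bf R. Lipshitz, P. Ozsv\'ath, D. Thurston}, {\it Bimodules in bordered Heegaard Floer homology}, Geom. Topol. 19 (2015), 525--724

\bibitem{Ni1}{\bf Y. Ni}, {\it Knot Floer homology detects fibred knots}, Invent. Math. 170 (2007), 577--608

\bibitem{Ni2}{\bf Y. Ni}, {\it Heegaard Floer homology and fibred $3$--manifolds}, Amer. J. Math. 131 (2009), 1047--1063

\bibitem{Ni3}{\bf Y. Ni}, {\it Some applications of Gabai's internal hierarchy}, arXiv:1111.0914

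\bibitem{OS1}{\bf P. Ozsv\'ath, Z. Szab\'o}, {\it Holomorphic disks and topological invariants for closed three-manifolds}, Ann. of Math. (2) 159 (2004), 1027--1158

\bibitem{OS2}{\bf P. Ozsv\'ath, Z. Szab\'o}, {\it Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. (2) 159 (2004), 1159--1245

\bibitem{OS3}{\bf P. Ozsv\'ath, Z. Szab\'o}, {\it Holomorphic disks and genus bounds}, Geom. Topol. 8 (2004), 311--334

\bibitem{Sch}{\bf M. Scharlemann}, {\it Sutured manifolds and generalized Thurston norms}, J. Differential Geom. 29 (1989), 557--614

\end{thebibliography}
\end{document}
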